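\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Optimal Quantum Dispersion in Nearest-Neighbour Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct limit-periodic nearest-neighbour Hamiltonians on $\Z$, arbitrarily close to the discrete Laplacian, that disperse at the rate $|t|^{-1/2+o(1)}$. The Laplacian itself has exponent $1/3$, no periodic operator of finite range does better, and no bounded operator of finite range can exceed $1/2$. The examples come from a family of random paperfolding chains with singular continuous spectrum, whose dispersive exponent we determine exactly: it is half the correlation dimension of the spectral measures. The proof rests on square-root cancellation for exponential sums over random quadratic Julia sets, which also shows that these sets are Salem sets.
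\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and results on dispersion}
How quickly can a wave packet flatten on a lattice? For a bounded self-adjoint operator $H$ on $\ell^2(\Z^d)$, this is measured by the \emph{dispersive exponent}
$$
\beta(H):=\sup\{\beta\ge0:\ \|e^{-itH}\|_{\ell^1\to\ell^\infty}\lesssim|t|^{-\beta}\text{ as }|t|\to\infty\}.
$$
On the real line the free evolution decays like $|t|^{-1/2}$. On $\Z$, the Laplacian $(\Delta u)(n)=u(n+1)+u(n-1)$ only has $\beta(\Delta)=1/3$, because its Floquet function has inflection points \cite{SK}. Much work has gone into showing that this rate survives perturbation. It does for short-range potentials \cite{PS} and for all periodic potentials \cite{DFY}. Estimates with an arbitrarily small loss in the exponent have been obtained for small analytic quasiperiodic potentials \cite{BZ} and for rapidly approximable limit-periodic ones \cite{BDFY}.

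Leclerc, Sabri and Sahlsten \cite{LSS} recently showed that roughness can accelerate dispersion. Their crystals have Weierstrass functions as Floquet functions, and arbitrarily large $\beta(H)$. The hopping in these examples has infinite range, and the second moment of the position is infinite at every nonzero time. In finite range one always has $\beta(H)\le1/2$, and it is pointed out in \cite[\S3.2]{LSS} that the best exponent on record for locally finite crystals is $1/3$. We know of no earlier bounded operator of finite range on $\Z$, periodic or not, with $\beta(H)>1/3$. (Unbounded Jacobi operators can be faster \cite{KoT}.)

Our first result closes the gap between $1/3$ and $1/2$.

\begin{theorem}\label{thm:half}
For every $\eps_0>0$ there is a Jacobi operator
$$(Hu)(n)=w_nu(n+1)+w_{n-1}u(n-1)+V_nu(n),\qquad n\in\Z,$$
with limit-periodic weights $w_n>0$ and a $2$-periodic potential, such that $\|H-\Delta\|\le\eps_0$ and
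$$
\|e^{-itH}\|_{\ell^1(\Z)\to\ell^\infty(\Z)}=|t|^{-1/2+o(1)},\qquad |t|\to\infty.
$$
\end{theorem}

So an arbitrarily weak, static, nearest-neighbour perturbation gives the lattice the dispersive exponent of the continuum.

\subsection{From paperfolding chains to exponential sums}
Let $r=(r_0,r_1,\dots)\in(0,1)^\N$. Define a \emph{paperfolding sequence} by
$$\alpha_0=0,\qquad \alpha_n=(-1)^kr_{j+1}\quad\text{if }n=2^j(2k+1),\ j\ge0,\ k\in\Z,$$
and let $H_r$ be the Jacobi operator with
\begin{equation}\label{e:model}
w_n=\tfrac12\sqrt{(1-r_0^2)(1+\alpha_n)(1-\alpha_{n+1})},\qquad V_n=-(-1)^nr_0 .
\end{equation}
There is one parameter for each dyadic length scale. We have $\|2H_r-\Delta\|\lesssim\sup_jr_j$, and $H_r$ is limit-periodic if $r_j\to0$.

Let $\mu_n$ be the spectral measure of $\delta_n$, and define the uniform \emph{correlation dimension}
$$
D(H):=\sup\Big\{s\in[0,1]:\ \sup_{n\in\Z}\iint|x-y|^{-s}\,d\mu_n(x)\,d\mu_n(y)<\infty\Big\}.
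$$
It is classical that the correlation dimension governs the \emph{time-averaged} return probability \cite{KPG,La}. In particular, the Fourier formula for the energy integral gives
\begin{equation}\label{e:easy}
\beta(H)\le D(H)/2
\end{equation}
for every bounded Jacobi operator. For random paperfolding chains we show that the same rate holds at all times and between all pairs of sites.

\begin{theorem}\label{thm:exact}
Let $r_0,r_1,\dots$ be independent and identically distributed, with a bounded density compactly supported in $(0,1)$.
\begin{itemize}
\item[(1)] There is $\beta_*>0$, depending only on the law, such that almost surely $H_r$ has purely singular continuous spectrum and
$$\beta(H_r)=D(H_r)/2=\beta_*.$$
\item[(2)] For the uniform law on $[s^2,s]$, the exponent $\beta_*$ is continuous in $s\in(0,1)$. It tends to $1/2$ as $s\to0$ and to $0$ as $s\to1$.
\end{itemize}
\end{theorem}

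We are not aware of an earlier exact determination of a positive dispersive exponent for singular continuous spectrum. For comparison, Leclerc \cite{Le} obtains power Fourier decay, with an unspecified exponent, for the density of states of the weakly coupled Fibonacci Hamiltonian.

The operators $H_r$ satisfy an exact autosimilarity relation, and their spectrum is the Julia set of a sequence of quadratic polynomials. They are a local variant of the Julia matrices of \cite{BBM,BGH}. See \cite{AG} for sequences of polynomials, \cite{CT} for a related birth-and-death chain, and \cite{BS} for transport. Autosimilarity turns $e^{-itH_r}(n,m)$ into an exponential sum over nested square roots, with polynomially many terms but only about $\log t$ random parameters. Our main estimate, Theorem~\ref{thm:sum}, gives square-root cancellation in such sums.

The use of high moments, with one random parameter per scale, goes back to Salem \cite{Sa}. His sets are linear, and he needs many pieces at each step to exclude additive relations. Here there are two pieces, and the relations are excluded by the branch point of the square root.

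\subsection{Implications on Fourier dimension}
A compact set $\Sigma\subset\R$ is a \emph{Salem set} if for every $s<\dim_H\Sigma$ it carries a probability measure with $|\widehat\nu(t)|\lesssim|t|^{-s/2}$. Nonlinear dynamically defined Cantor sets often have positive Fourier dimension, but the sum-product and transfer operator methods give small exponents, see \cite{BD,Le} and the survey \cite{Sah}. In our setting the exponent is optimal.

\begin{theorem}\label{thm:salem}
Under the assumptions of Theorem~\ref{thm:exact}, the random quadratic Julia set $\sigma(H_r)$ is almost surely a Salem set.
\end{theorem}

\subsection{Further dispersion results}
Two elementary obstructions show that Theorem~\ref{thm:half} is sharp and that aperiodicity is necessary.

\begin{proposition}\label{prop:limits}
Let $H$ be bounded, self-adjoint and of finite range on $\ell^2(\Z^d)$. Then $\|e^{-itH}\|_{\ell^1\to\ell^\infty}\gtrsim|t|^{-d/2}$ for large $|t|$. If $d=1$ and $H$ is periodic, then $\|e^{-itH}\|_{\ell^1\to\ell^\infty}\gtrsim|t|^{-1/3}$ for large $|t|$.
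\end{proposition}

Letting a copy of $H$ act in each coordinate of $\Z^d$ raises the $\ell^1\to\ell^\infty$ norm of $e^{-itH}$ to the power $d$. Hence Theorems~\ref{thm:half} and~\ref{thm:exact} give a complete list of the possible exponents.

\begin{corollary}
The dispersive exponents of bounded self-adjoint operators of finite range on $\Z^d$ form exactly the interval $[0,d/2]$. Each is attained by a nearest-neighbour operator.
\end{corollary}

By \cite{KeT}, the operators with exponent $d/2$ satisfy the Strichartz estimates $\|e^{-itH}u\|_{L^q_t\ell^p}\lesssim\|u\|_{\ell^2}$ whenever $p,q\ge2$ and $2/q+d/p<d/2$. For the Laplacian of $\Z^d$, the right side of this condition is $d/3$ \cite{SK}.

\subsection{Prospects for the theory}
We leave three questions open.

\medskip
(a) \emph{Constant hopping.} The autosimilarity relation requires the edge weights to vary. Can an operator $\Delta+V$ have exponent $1/2$?

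\medskip
(b) \emph{The endpoint.} Can the term $o(1)$ in Theorem~\ref{thm:half} be removed?

\medskip
(c) \emph{Explicit parameters.} The sequence $r$ in Theorem~\ref{thm:half} is chosen at random. Does $\beta(H_r)=D(H_r)/2$ hold for constant sequences?

\subsection*{Organisation of the paper}
Section~\ref{sec:sums} reduces dispersion to exponential sums and proves square-root cancellation. Section~\ref{sec:main} relates the resulting bound to the spectral measures and deduces Theorems~\ref{thm:half}--\ref{thm:salem}. Section~\ref{sec:limits} proves Proposition~\ref{prop:limits}.

\section{Dispersion and exponential sums}\label{sec:sums}

We fix a compact interval $I\subset(0,1)$. Constants may depend on $I$.

\subsection{Inverse branches}
For $\rho\in[0,1)$ put
$$
f_\rho(z)=\frac{2z^2-1-\rho^2}{1-\rho^2},\qquad g_{\pm,\rho}(z)=\pm\sqrt{1-\tfrac12(1-\rho^2)(1-z)} .
$$
The maps $g_{\pm,\rho}$ are the inverse branches of $f_\rho$, and they send $[-1,1]$ onto $\pm[\rho,1]$. We have
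\begin{equation}\label{e:factor}
1-f_\rho(z)=\frac{2(1-z)(1+z)}{1-\rho^2},\qquad 1+f_\rho(z)=\frac{2(z-\rho)(z+\rho)}{1-\rho^2}.
\end{equation}
For a word $\ba=a_0\dots a_{J-1}\in\{+,-\}^J$, write $\ba|k$ for its prefix of length $k$, and set
$$
g_\ba=g_{a_0,r_0}\circ\dots\circ g_{a_{J-1},r_{J-1}},\qquad K_\ba=g_\ba([-1,1]),\qquad E_\ba=g_\ba(0),\qquad \ell_\ba=|g_\ba'(0)|.
$$
By \eqref{e:factor}, $|f_\rho'(x)|\sqrt{1-x^2}\ge2\sqrt{1-f_\rho(x)^2}$ for $\rho\le|x|\le1$. Hence $\ell_\ba\le2^{-J}$ and $|K_\ba|\le\pi2^{-J}$.

Let $\delta=(\min I)^2$, $\mathcal U=\{|z|<1+\delta\}$, $\mathcal D=\{|z|\le1+\delta/2\}$ and $\Gamma=\partial\mathcal D$. For $\rho\in I$, the two branches are univalent near $\overline{\mathcal U}$. They map it into the disc of radius $1+\delta/4$, and into opposite open half-planes. So there is a convex complex neighbourhood $\mathcal I$ of $I$ such that $g_{\pm,\rho}(\mathcal U)\subset\mathcal D$ and $\pm\operatorname{Re}g_{\pm,\rho}\ge c>0$ on $\mathcal U$ for $\rho\in\mathcal I$. By the Schwarz--Pick lemma, compositions contract exponentially. With Koebe's theorem and the chain rule this gives, for $\zeta,\zeta'\in\mathcal D$ and parameters in $\mathcal I$,
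\begin{equation}\label{e:dist}
|g_\ba(\zeta)-g_\ba(\zeta')|\asymp\ell_\ba|\zeta-\zeta'|,\qquad |\partial_{r_j}\log g_\ba'(\zeta)|\lesssim1.
\end{equation}
For real parameters it follows that
\begin{equation}\label{e:ratio}
C^{-(J-k)}\lesssim\ell_\ba/\ell_{\ba|k}\lesssim2^{-(J-k)} .
\end{equation}

\subsection{Decimation}\label{sec:dec}
Write $H=H_r$, and let $H^{(j)}$ be the operator with parameters $(r_j,r_{j+1},\dots)$. We have $H=-r_0S+\sqrt{1-r_0^2}\,P$, where $S$ is multiplication by $(-1)^n$, and $P$ has zero diagonal and weights $p_n=\frac12\sqrt{(1+\alpha_n)(1-\alpha_{n+1})}$. The inequality of arithmetic and geometric means gives $\|P\|\le1$. Since $SP=-PS$, we get $\|H\|\le1$ and $f_{r_0}(H)=2P^2-1$. From $\alpha_{2k\pm1}=\pm(-1)^kr_1$ we compute
$$
2p_{2k}p_{2k+1}=\tfrac12\sqrt{(1-r_1^2)(1+\alpha_{2k})(1-\alpha_{2k+2})},\qquad 2(p_{2k-1}^2+p_{2k}^2)-1=-(-1)^kr_1 .
$$
Identifying $2\Z$ with $\Z$, this is the \emph{autosimilarity relation}
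\begin{equation}\label{e:auto}
f_{r_0}(H)|_{\ell^2(2\Z)}=H^{(1)} .
\end{equation}
For $z\ne r_0$, the Schur complement of $z-H$ on $\ell^2(2\Z)$ is therefore a nonzero multiple of $f_{r_0}(z)-H^{(1)}$. So $z\in\sigma(H)$ if and only if $f_{r_0}(z)\in\sigma(H^{(1)})$. The orbit $r_0\mapsto-1\mapsto1\mapsto1\mapsto\cdots$ stays in $[-1,1]$, and each $\sigma(H^{(j)})$ is an infinite subset of $[-1,1]$. Hence
$$\sigma(H)=\bigcap_{J}\bigcup_{|\ba|=J}K_\ba .$$

Next we follow solutions of $Hu=zu$ through \eqref{e:auto}. To the edge $n$, joining $n$ to $n+1$, attach the numbers $\sqrt{1+\alpha_n}\,u(n)$ and $\sqrt{1-\alpha_{n+1}}\,u(n+1)$. Call $X_n$ the one at the even endpoint and $Y_n$ the one at the odd endpoint. Define $U_n=(\xi_n,\eta_n)^T$ by
\begin{equation}\label{e:coord}
2X_n=(1+r_0)\xi_n+(1-r_0)\eta_n,\qquad 2Y_n=\sqrt{1-r_0^2}\,(\eta_n-\xi_n).
\end{equation}
In these coordinates the Wronskian $\mathcal W(u,\tilde u)=w_n(u(n+1)\tilde u(n)-u(n)\tilde u(n+1))$ equals $-\frac14(1-r_0^2)\det(U_0,\tilde U_0)$.

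The sequence $u(2\,\cdot)$ is a solution for $H^{(1)}$ at $z'=f_{r_0}(z)$. We mark its coordinates on the edge $\lfloor n/2\rfloor$ with primes. Put $d=0$ if the even endpoint of the edge $n$ is divisible by $4$, and $d=1$ otherwise. Let $y$ be the value of $u$ at the odd endpoint. The equation at that site reads
$$2(z-r_0)y=\sqrt{(1-r_0^2)(1-r_1)}\;\eta'.$$
Moreover $(X_n,Y_n)$ equals $(X',\sqrt{1-r_1}\,y)$ if $d=0$, and $(Y',\sqrt{1+r_1}\,y)$ if $d=1$. Substituting in \eqref{e:coord} gives
\begin{equation}\label{e:step}
\begin{pmatrix}1+z&1-z\\ r_0-z&z-r_0\end{pmatrix}U_n=D_dU',\qquad
\begin{aligned}D_0&=\diag(1+r_1,1-r_1),\\ D_1&=\sqrt{1-r_1^2}\,\diag(-1,1).\end{aligned}
\end{equation}

The matrix on the left is singular at $z=r_0$. We remove the singularity by a change of frame with four \emph{states} $\kappa=(\kappa_+,\kappa_-)\in\{0,1\}^2$. Put
$$T_\kappa(z)=\diag\big((1-z)^{\kappa_+},(1+z)^{\kappa_-}\big).$$
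The letter $+$ sends $\kappa$ to $\kappa'=(\kappa_+,1)$, and the letter $-$ sends it to $\kappa'=(\kappa_-,0)$. For $z=g_{\pm,r_0}(z')$, consider
\begin{equation}\label{e:regular}
T_{\kappa'}(z')^{-1}\begin{pmatrix}1+z&1-z\\ r_0-z&z-r_0\end{pmatrix}T_\kappa(z).
\end{equation}
On the branch $\pm$, the functions $1\pm z$ and $z\pm r_0$ do not vanish. So by \eqref{e:factor}, the factor $(z-r_0)(1+z')^{-\kappa_-'}$ in the second row is holomorphic without zeros. The first row is divided by a nonvanishing multiple of $(1\mp z)^{\kappa_\pm}$, which divides both of its entries. Thus \eqref{e:regular} is holomorphic with nonvanishing determinant, and its entries can vanish only where $z^2=1$.

Let $N(z')$ be the inverse of \eqref{e:regular}, multiplied by a holomorphic scalar chosen so that $\det(ND_0)=g'_{\pm,r_0}(z')$. Shrinking $\mathcal I$, we may assume that $N^{\pm1}$ are bounded and holomorphic in $(z',r_0,r_1)\in\mathcal U\times\mathcal I^2$. For a word $\ba$ of length $J$, a sequence $\bd\in\{0,1\}^J$ and an initial state $\kappa$, define
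$$
G^\kappa_{\bd,\ba}(\zeta)=N_0(z_1)D_{d_0}\cdots N_{J-1}(z_J)D_{d_{J-1}},\qquad z_J=\zeta,\quad z_j=g_{a_j,r_j}(z_{j+1}).
$$
The $j$-th factor uses the parameters $r_j,r_{j+1}$, the letter $a_j$ and the current state. We have $|\det G^\kappa_{\bd,\ba}|=|g_\ba'|$. We omit $\kappa$ when $\kappa=(0,0)$.

Iterating $n\mapsto\lfloor n/2\rfloor$ assigns a sequence $\bd(n)\in\{0,1\}^J$ to each edge. Every sequence occurs exactly once in each \emph{cell} $\{n:\lfloor n/2^J\rfloor=k\}$. Let $\zeta\in\Gamma$ and let $v$ solve $H^{(J)}v=\zeta v$. Let $\widetilde V_k$ be its coordinate vector on the edge $k$, multiplied by $T_\kappa(\zeta)^{-1}$, where $\kappa$ is now the final state of $\ba$. Extend $v$ to a solution $u$ of $Hu=g_\ba(\zeta)u$, and multiply $u$ by the product of the normalising scalars. Then
\begin{equation}\label{e:lift}
U_n=G_{\bd(n),\ba}(\zeta)\widetilde V_{\lfloor n/2^J\rfloor}\qquad\text{for all }n\in\Z.
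\end{equation}
We write $R(n,m;z)$ for the kernel of $(z-H)^{-1}$.

\begin{lemma}\label{lem:green}
Assume $r_0,\dots,r_J\in I$ and $\sup_jr_j\le\max I$. For $n\le m$, $\zeta\in\Gamma$ and each state $\kappa$, there is a bilinear form $\Lambda$ on $2\times2$ matrices, with $\|\Lambda\|\lesssim1$, such that
$$
R(n,m;g_\ba(\zeta))\,g_\ba'(\zeta)=\Lambda\big(G_{\bd(n),\ba}(\zeta),G_{\bd(m),\ba}(\zeta)\big)
$$
for all words $\ba$ of length $J$ with final state $\kappa$.
\end{lemma}

\begin{proof}
Let $v_\pm$ be nonzero solutions for $H^{(J)}$ that are square summable at $\pm\infty$, and let $u_\pm$ be given by \eqref{e:lift}. Then
\begin{equation}\label{e:weyl}
R(n,m;g_\ba(\zeta))=\frac{u_-(n)u_+(m)}{\mathcal W(u_-,u_+)},\qquad
\mathcal W(u_-,u_+)=-\tfrac14(1-r_0^2)\,g_\ba'(\zeta)\det(\widetilde V_0^-,\widetilde V_0^+).
\end{equation}
This has the required form. Since $T_\kappa^{\pm1}$ are bounded on $\Gamma$, it remains to bound $v_-(k)v_+(l)/\mathcal W(v_-,v_+)$ for $k\le l+1$. For $k\le l$ this is an entry of $(\zeta-H^{(J)})^{-1}$, so it is at most $2/\delta$ in modulus. For $k=l+1$ it differs from such an entry by the reciprocal of a weight of $H^{(J)}$.
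\end{proof}

\subsection{Dispersion and square-root cancellation}
Given $L$, we cut each word $\ba$ into consecutive \emph{blocks} $\ba^{(0)},\ba^{(1)},\dots$ of length $L$, the last of which may be shorter.

\begin{theorem}[Square-root cancellation]\label{thm:sum}
Let $p\ge1$ and $\eps>0$. If $L\ge L_0(I,p,\eps)$ and $J\ge J_0(I,p,\eps,L)$, the following holds. Let $r^*\in I^J$ and $t\in\R$, and let $\mathcal B$ be a set of words of length $J$ with $|t|\ell_\ba(r^*)\ge1$. For $\ba\in\mathcal B$, let $A_\ba$ be holomorphic on the polydisc $\max_j|r_j-r_j^*|<3/J$, with
$$
|A_\ba|\le\omega(\ba):=\prod_l\omega_l(\ba^{(l)}),\qquad\text{where }\omega_l\ge0\text{ and }\sum_\bb\omega_l(\bb)^2\le1 .
$$
Then, on the cube $Q=\{r\in\R^J:\max_j|r_j-r^*_j|\le1/J\}$,
$$
\Big(\frac1{|Q|}\int_Q\Big|\sum_{\ba\in\mathcal B}A_\ba(r)e^{-itE_\ba(r)}\Big|^{2p}dr\Big)^{1/2p}\le e^{\eps J}.
$$
\end{theorem}

We first explain how this gives dispersion. For $0\le\beta\le1/2$ define
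$$
Z_{0,J}(\beta)=\max_{\kappa,\bd}\sum_{|\ba|=J}\ \max_{\zeta\in\mathcal D}\ \|G^\kappa_{\bd,\ba}(\zeta)\|^4\,|g_\ba'(\zeta)|^{-2\beta}.
$$
This is a continuous function of $r_0,\dots,r_J$. Let $Z_{j,k}$ be $Z_{0,k-j}$ evaluated at $r_j,\dots,r_k$. Then $Z_{i,k}\le Z_{i,j}Z_{j,k}$ for $i\le j\le k$. Let $\Pi_{J,L}(\beta)$ be the product of the $Z_{j,k}(\beta)$ over the blocks $[j,k)$ of $[0,J)$, with $\Pi_{0,L}=1$.

\begin{proposition}\label{prop:red}
Let $\beta\in[0,1/2]$, $\eps>0$ and $q\ge1$. If $L$ is large, and then $T=2^K$ is large, there is a set $\mathcal E_K\subset I^{K+1}$ of Lebesgue measure at most $T^{-q}$ with the following property. If $(r_0,\dots,r_K)\in I^{K+1}\setminus\mathcal E_K$ and $\sup_jr_j\le\max I$, then
$$
\|e^{-itH_r}\|_{\ell^1\to\ell^\infty}\le T^{-\beta+\eps}\max_{0\le J\le K}\Pi_{J,L}(\beta)^{1/2}\qquad\text{for }T\le|t|\le2T .
$$
\end{proposition}

\begin{proof}[Proof assuming Theorem~\ref{thm:sum}]
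Since $\|H_r\|\le1$, it suffices to treat $t\in T^{-1}\Z$. Tile $I^{K+1}$ by cubes of side between $1/(2K)$ and $1/K$, and fix a tile with centre $r^*$. Let $C_1\ge1$ bound the ratios $\ell_{\ba|k}/\ell_{\ba|k+1}$. Let $\mathcal Z$ be the set of words that are minimal subject to $T\ell_\ba(r^*)\le C_1$. These words satisfy $T\ell_\ba(r^*)\ge1$ and $cK\le|\ba|\le K$. The curves $g_\ba(\Gamma)$, $\ba\in\mathcal Z$, bound disjoint domains that cover the spectrum. Hence
$$
e^{-itH}(n,m)=\frac1{2\pi i}\sum_{\ba\in\mathcal Z}\oint_\Gamma e^{-itg_\ba(\zeta)}R(n,m;g_\ba(\zeta))\,g_\ba'(\zeta)\,d\zeta .
$$
The kernel is symmetric, so we may take $n\le m$. By Lemma~\ref{lem:green}, it is bounded by a constant times a sum of $O(K)$ integrals $\int_\Gamma|\mathcal S(\zeta)||d\zeta|$, where
$$
\mathcal S(\zeta)=\sum_{\ba}e^{-itg_\ba(\zeta)}\,[G_{\bd,\ba}(\zeta)]\,[G_{\bd',\ba}(\zeta)] .
$$
Here $\ba$ runs over the words of $\mathcal Z$ with a given length $J$ and a given final state, and the brackets denote given matrix entries. These sums involve only $r_0,\dots,r_J$. As $n,m$ range over $\Z$ and $t$ varies, there are $O(T^4)$ of them.

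Freeze $r_J$ and write the summand as $A_\ba e^{-itE_\ba}$. By \eqref{e:dist}, on the polydisc of Theorem~\ref{thm:sum} we have $|g'_\ba(\zeta)|\asymp1/T$ and $t(g_\ba(\zeta)-E_\ba)=O(1)$. So
$$
|A_\ba|\lesssim T^{-\beta}\,\|G_{\bd,\ba}\|\,\|G_{\bd',\ba}\|\,|g_\ba'|^{-\beta}\le T^{-\beta}\prod_l\tilde\omega_l(\ba^{(l)}).
$$
Here $\tilde\omega_l$ is the same expression $\|G\|\|G\||g'|^{-\beta}$ for the $l$-th block, maximised over $\mathcal D$, the four initial states and the polydisc. Fix $L$ and let $K$ be large. By Cauchy--Schwarz and uniform continuity, $\sum_\bb\tilde\omega_l(\bb)^2$ is at most $5$ times the $l$-th factor of $\Pi_{J,L}(\beta)$, at every point of the tile.

Now apply Theorem~\ref{thm:sum} with $\eps/10$, followed by the inequalities of Minkowski and Markov. The cube $Q$ contains the projection of the tile to $\R^J$, and its volume is at most $(4K/J)^J\le e^{4K}$ times larger. For large $L$ we obtain
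$$\int_\Gamma|\mathcal S||d\zeta|\le T^{-\beta+\eps/2}\,\Pi_{J,L}(\beta)^{1/2}$$
outside a proportion $e^{4K}T^{-p\eps/2}$ of the tile. Choose $p$ large in terms of $\eps$ and $q$, and sum over the $O(T^4)$ choices and over the tiles.
\end{proof}

\subsection{Proof of square-root cancellation}
Expanding the $2p$-th power produces phases $\sum_i\pm E_{\ba^i}$. The first lemma gives a condition under which such a phase really depends on a given parameter. Let $\Omega=\mathcal U\cup(\C\setminus\R)$. This domain is simply connected and symmetric. For real parameters, each $g_\ba$ extends to a univalent map $\Omega\to\Omega$.

\begin{lemma}[Separation]\label{lem:sep}
For $p\in\N$ and $\gamma>0$ there are $m\ge1$ and $c>0$ with the following property. Let $h_1,\dots,h_{2p}$ be univalent on $\Omega$, with $\gamma\le|h_i'(0)|\le1/\gamma$. Let $y_1,\dots,y_{2p}\in[0,1]$ satisfy $y_1\ge\gamma$ and $|y_1-y_i|\ge\gamma$ for $i\ne1$. Then
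$$\Psi(\rho)=\sum_ih_i\Big(\sqrt{1-(1-\rho^2)y_i}\Big)$$
satisfies $\max_{1\le k\le m}|\Psi^{(k)}(\rho)|\ge c$ for all $\rho\in I$.
\end{lemma}

\begin{proof}
We may assume $h_i(0)=0$. By Koebe's theorem the data then form a compact set. So if the lemma fails, $\Psi$ is constant for some admissible data. By analytic continuation, $\sum_ih_i(\sqrt{1-\sigma y_i})$ is constant on $\operatorname{Im}\sigma>0$.

Let $\sigma\to1/y_1$. For $i\ne1$, the square root tends either to a point of $(0,1]$ or to a nonzero imaginary number. In both cases the limit lies in $\Omega$, and the $i$-th term has bounded derivative. The derivative of the first term is unbounded, because $h_1'(0)\ne0$. This is a contradiction.
\end{proof}

A single parameter gives only a small power saving, so we must multiply the savings from many parameters. The next lemma does this for weakly coupled functions. The dimension count in its proof is in the spirit of the inequality between multiplicity and log canonical threshold in \cite{dFEM}. For a power series $F$ in $M$ variables, let $\|F\|_1$ be the sum of the moduli of its coefficients.

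\begin{lemma}[Non-concentration]\label{lem:sub}
For $m,M\ge1$ there are $\eps_1>0$ and $C$ with the following property. If $\|\psi_i-x_i^{m_i}\|_1\le\eps_1$ with $0\le m_i\le m$ for $i=1,\dots,M$, then
$$
\big|\{x\in[-1,1]^M:\ \max_i|\psi_i(x)|\le\tau\}\big|\le C\tau^{M/(4m)}\qquad\text{for }0<\tau<1/2 .
$$
\end{lemma}

\begin{proof}
Take $\eps_1$ with $(1+\eps_1)^M=3/2$. The set is empty if some $m_i=0$, so assume that all $m_i\ge1$. For multi-indices $\nu$ with $|\nu|=M$, put $e_\nu=\prod_ix_i^{\nu_im_i}$. The number of monomials divisible by none of the $e_\nu$ is
$$\binom{2M-1}{M}\prod_im_i<(4m)^M .$$
Let $\pi$ be the projection onto their span. Assign each remaining monomial to one $e_\nu$ that divides it. This gives a linear decomposition
$$F=\pi F+\sum_\nu e_\nu\,\pi_\nu F,\qquad \sum_\nu\|\pi_\nu F\|_1\le\|F\|_1.$$
The operator $\mathcal TF=\pi F+\sum_\nu\psi^\nu\pi_\nu F$ is within $1/2$ of the identity. So it is invertible, with $\|\mathcal T^{-1}\|\le2$.

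Counting dimensions, we find a polynomial $\mathcal P$ of degree less than $4m$ in each variable, with $\|\mathcal P\|_1=1$ and $\pi\mathcal T^{-1}\mathcal P=0$. Then $\mathcal P=\sum_\nu\psi^\nu\pi_\nu\mathcal T^{-1}\mathcal P$, so $|\mathcal P|\le2\tau^M$ on our set.

For a polynomial $F$ in one variable of degree less than $4m$, factorisation gives $\int_{-1}^1|F|^{-1/(4m)}\lesssim_m\|F\|_1^{-1/(4m)}$. Applying this to one variable at a time gives $\int_{[-1,1]^M}|\mathcal P|^{-1/(4m)}\le C$. The lemma follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
We may assume that $\eps<1$ and, by H\"older's inequality, that $p$ is an integer with $p\ge2/\eps$.

\smallskip
\emph{Step 1: words of equal size.} Sort $\mathcal B$ according to the integers $\lfloor\log\ell_{\ba|k}(r^*)\rfloor$, $k\in L\N$. By \eqref{e:ratio} there are at most $(CL)^{J/L+1}$ classes. Fix one class, and let $\ell_k$ denote the common size of $\ell_{\ba|k}(r^*)$ for $k\in L\N$. Put $\tau=2^{-\eps J/4}$. By \eqref{e:ratio},
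\begin{equation}\label{e:room}
|t|\ell_k\gtrsim\tau^{-4}\qquad\text{for }k\le(1-\eps)J .
\end{equation}
Let $\chi$ be a product of smooth bumps with $1_Q\le\chi\le1_{2Q}$, whose derivatives of order $j$ are $O_j(J^j)$. We must bound the sum, over all $2p$-tuples $(\ba^1,\dots,\ba^{2p})$ in the class, of
$$
\mathcal J=\frac1{|2Q|}\int\chi\prod_{i\le p}A_{\ba^i}\prod_{i>p}\overline{A_{\ba^i}}\ e^{-it\Phi}\,dr,\qquad
\Phi=\sum_{i\le p}E_{\ba^i}-\sum_{i>p}E_{\ba^i}.
$$
Put $\omega_*=\prod_i\omega(\ba^i)$. Call $l$ \emph{admissible} if $l\ge1$ and $(l+1)L\le(1-\eps)J$. Call an admissible $l$ \emph{lonely} for the tuple if the $l$-th block of some word differs from the $l$-th blocks of the other $2p-1$ words, and also from $+\cdots+$.

We claim that there is $M_*$, independent of $J$, such that for large $J$
\begin{equation}\label{e:claim}
|\mathcal J|\le2^{-pJ}\omega_*\qquad\text{if at least $M_*$ indices are lonely.}
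\end{equation}
In Steps 2--4, constants may depend on $p,\eps,L$, but not on $J$, $t$ or the tuple.

\smallskip
\emph{Step 2: one lonely index.} Let $l$ be lonely because of $\ba^1$, say, and let $k=lL$. Let $1-2y_i$ be the point $E_\bc$, where $\bc$ is $\ba^i$ with its first $k$ letters removed and the parameters are $r_k,r_{k+1},\dots$. Then
$$E_{\ba^i}=g_{\ba^i|k-1}\Big(\pm\sqrt{1-(1-r_{k-1}^2)y_i}\Big).$$
Distinct intervals $K_\bb$ with $|\bb|=L$ are uniformly separated, and $1\in K_{+\cdots+}$. So Lemma~\ref{lem:sep} applies to $\Phi/\ell_k$ as a function of $r_{k-1}$, with $\gamma=\gamma(I,L)$. Put
$$\phi_k=\ell_k^{-1}\partial_{r_{k-1}}\Phi .$$
At every point of $2Q$ with $r_{k-1}=r_{k-1}^*$, we obtain
\begin{equation}\label{e:order}
\max_{0\le j<m}|\partial_{r_{k-1}}^j\phi_k|\ge c .
\end{equation}
Here $m$ depends only on $I,p,L$. Fix $M$ so large that $\tau^{M/(4m)}\le4^{-pJ}$.

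\smallskip
\emph{Step 3: many lonely indices.} Let $M_*=MB$, where $B$ is chosen below. Among the lonely positions $k=lL$, select $k_1<\dots<k_M$ with gaps at least $B$. Put $s_i=r_{k_i-1}-r^*_{k_i-1}$, and freeze the other coordinates of $r\in2Q$.

By \eqref{e:dist}, the functions $\phi_{k_i}(s)$ are holomorphic and bounded on a polydisc of fixed radius, with bounds independent of $B$. Since $\partial_{s_j}\phi_{k_i}=(\ell_{k_j}/\ell_{k_i})\partial_{s_i}\phi_{k_j}$, on a smaller polydisc we have
$$\partial_{s_j}\phi_{k_i}=O(2^{-B})\qquad\text{for }j>i.$$
Let $\sum_jc_{ij}s_i^j$ be the restriction of $\phi_{k_i}$ to the $s_i$-axis. For all small radii $R_1,\dots,R_M$, Cauchy's estimates give
\begin{equation}\label{e:decouple}
\Big\|\phi_{k_i}(R_1x_1,\dots,R_Mx_M)-\sum_jc_{ij}R_i^jx_i^j\Big\|_1\le C\Big(2^{-B}+\max_{j<i}R_j\Big).
\end{equation}

We want $R_i$ such that one term $|c_{im_i}|R_i^{m_i}$, with $m_i<m$, is at least $2/\eps_1$ times the sum of all the other terms $|c_{ij}|R_i^j$. By \eqref{e:order}, the largest term is $\gtrsim R_i^{m-1}$, while the terms with $j\ge m$ sum to $O(R_i^m)$. Two nonzero terms are within a given factor of each other only when $\log R_i$ lies in an interval of bounded length. So for every small $R$, a suitable $R_i$ exists in $[c'R,R]$, with $c'>0$ fixed.

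Choose $R_M,R_{M-1},\dots,R_1$ in this order, each much smaller than the $m$-th power of the previous one. These radii are bounded below independently of $J$ and $B$. Finally choose $B$ large. Then the right side of \eqref{e:decouple} is at most $\frac12\eps_1|c_{im_i}|R_i^{m_i}$ for each $i$. Lemma~\ref{lem:sub} applies after division by $c_{im_i}R_i^{m_i}$. For large $J$ it gives
\begin{equation}\label{e:small}
\big|\{s\in[-2/J,2/J]^M:\ \max_i|\phi_{k_i}(s)|\le2\tau\}\big|\lesssim\tau^{M/(4m)} .
\end{equation}

\smallskip
\emph{Step 4: non-stationary phase.} Let $\chi_0$ be smooth with $1_{[-1,1]}\le\chi_0\le1_{[-2,2]}$, and put $\chi_i=\chi_0(\phi_{k_i}/\tau)$. Insert in $\mathcal J$ the partition of unity
$$1=\prod_{i=1}^M\chi_i+\sum_{i=1}^M(1-\chi_i)\prod_{1\le j<i}\chi_j .$$
By \eqref{e:small}, the first term contributes $O(J^M\tau^{M/(4m)}\omega_*)$. On the support of the $i$-th summand, \eqref{e:room} gives $|t\,\partial_{s_i}\Phi|\gtrsim\tau^{-3}$. Integrate by parts $M$ times in $s_i$. A derivative of $\chi$ or of an amplitude costs $O(J)$. A derivative of $\chi_j$ or of $1/\phi_{k_i}$ costs $O(1/\tau)$. So these summands contribute $O(\tau^{2M}\omega_*)$. This proves \eqref{e:claim}.

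\smallskip
\emph{Step 5: counting.} By Cauchy--Schwarz, $\sum_\ba\omega(\ba)\le2^{J/2}$. So the tuples in \eqref{e:claim} contribute at most $1$ in total.

For the other tuples we use $|\mathcal J|\le\omega_*$. Fix the set of lonely indices, in at most $J^{M_*}$ ways, and sum block by block. Any block contributes at most $2^{pL}$. For an admissible index $l$ that is not lonely, partition $\{1,\dots,2p\}$ according to equality of the $l$-th blocks. There are at most $(2p)^{2p}$ partitions. A part of size $j\ge2$ contributes $\sum_\bb\omega_l(\bb)^j\le1$. A part of size one must carry the block $+\cdots+$, so it also contributes at most $1$. Hence
$$
\sum|\mathcal J|\le1+J^{M_*}(2p)^{2pJ/L}\,2^{p(\eps J+(M_*+3)L)} .
$$
Since $|2Q|=2^J|Q|$, summing over the classes bounds the norm in the theorem by
$$(2pCL)^{J/L}\,2^{J/(2p)}\,2^{\eps J/2}\,e^{o(J)} .$$
This is at most $e^{\eps J}$ when $L$, and then $J$, are large.
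\end{proof}

\section{Proof of Theorems \ref{thm:half}, \ref{thm:exact} and \ref{thm:salem}}\label{sec:main}

\subsection{Bounds through the spectral measures}
It remains to estimate $Z_{j,k}$. In this subsection $r\in I^\N$ is deterministic. Put
$$\mathcal M_k(\beta)=\sup_n\sum_{|\ba|=k}\mu_n(K_\ba)^2\,\ell_\ba^{-2\beta}.$$

\begin{lemma}\label{lem:meas}
For each $\bd\in\{0,1\}^J$ there is a sum $\nu$ of twelve measures $\mu_n$ such that, for all $|\ba|=J$,
\begin{equation}\label{e:meas}
\max_{\mathcal D}\|G_{\bd,\ba}\|^2\lesssim\sum_{k=0}^J\frac{\ell_\ba}{\ell_{\ba|k}}\,\nu(K_{\ba|k}).
\end{equation}
Consequently $Z_{3,J}(\beta)\lesssim J\sum_{k\le J}\mathcal M_k(\beta)$ for $J\ge3$ and $0\le\beta\le1/2$.
\end{lemma}

\begin{proof}
By the maximum principle we may take $\zeta\in\Gamma$. We first check that, for a nonzero solution of $H^{(J)}v=\zeta v$, the vectors $(X_k,Y_k)$ on three consecutive edges span $\C^2$. Suppose that a nonzero form $c_1X+c_2Y$ vanishes on all three. Let $v_e$ and $v_o$ be the values of $v$ at the even and odd interior sites. They are not both zero. With $\rho=r_J$, the equations at these two sites give
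$$
\big(c_2(\zeta+\rho)+c_1\sqrt{1-\rho^2}\big)v_e=0,\qquad \big(c_1(\zeta-\rho)+c_2\sqrt{1-\rho^2}\big)v_o=0 .
$$
If $v_ev_o\ne0$, then $\zeta^2=1$. If $v_e=0$, then $c_2=0$ and $\zeta=\rho$. If $v_o=0$, then $c_1=0$ and $\zeta=-\rho$. None of this is possible on $\Gamma$. By compactness, the spanning is uniform.

Take $v_\pm$ as in Lemma~\ref{lem:green}, normalised by $|\widetilde V_2^-|=|\widetilde V_3^+|=1$. Then $\det(\widetilde V_0^-,\widetilde V_0^+)=O(1)$, since the Wronskian is constant. For $G=G_{\bd,\ba}(\zeta)$, there are $k\in\{0,1,2\}$ and $l\in\{3,4,5\}$ with $|G\widetilde V_k^-|\,|G\widetilde V_l^+|\gtrsim\|G\|^2$.

Each of the cells $0,\dots,5$ contains one edge with sequence $\bd$. Let $\nu$ be the sum of the $\mu_n$ over the endpoints of these six edges. By \eqref{e:lift} and \eqref{e:weyl}, two of these endpoints $n\le m$ satisfy
$$
\|G\|^2\lesssim\ell_\ba\,|R(n,m;g_\ba(\zeta))|\le\ell_\ba\int\frac{d\nu(x)}{|g_\ba(\zeta)-x|}.
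$$
If $k\le J$ is maximal with $x\in K_{\ba|k}\cap\sigma(H)$, then $|g_\ba(\zeta)-x|\gtrsim\ell_{\ba|k}$ by \eqref{e:dist}. This proves \eqref{e:meas}.

Now square \eqref{e:meas}, apply Cauchy--Schwarz in $k$, and sum against $\ell_\ba^{-2\beta}$. The words $\ba$ with a given prefix $\bb$ satisfy $\sum_\ba(\ell_\ba/\ell_\bb)^{2-2\beta}\lesssim1$, because the $K_\ba$ are disjoint subintervals of $K_\bb$. This bounds the sum defining $Z_{0,J}$ for the initial state $(0,0)$. The words $---$, $--+$, $-+-$ and $+-+$ lead from $(0,0)$ to the four states. Restricting to these prefixes gives the bound on $Z_{3,J}$.
\end{proof}

\begin{lemma}[Delocalisation]\label{lem:deloc}
There is $\vartheta=\vartheta(I)<1$ such that $\mu_n(K_\ba)\lesssim\vartheta^{|\ba|}$ for all $n$ and $\ba$. Given $\eps>0$, one may take $\vartheta=e^\eps/2$ if $\max I$ is small enough in terms of $\eps$ alone.
\end{lemma}

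\begin{proof}
Let $|\ba|=J$, let $z$ be an interior point of $K_\ba$, and let $u$ be a real solution at $z$. Write $\xi^{(j)},\eta^{(j)}$ for the coordinates of $u(2^j\,\cdot)$. Let $\mathcal N_j(k)$ be the sum of $X_n^2+Y_n^2$ over $\lfloor n/2^j\rfloor=k$. We claim that for $j\le J$
\begin{equation}\label{e:gram}
\mathcal N_j(k)=\lambda_j\,(\xi^{(j)}_k)^2+\lambda_j'\,(\eta^{(j)}_k)^2,
\end{equation}
with $\lambda_j,\lambda'_j\ge0$ independent of $k$ and $u$. For $j=0$ this is the identity $2(X^2+Y^2)=(1+r_0)\xi^2+(1-r_0)\eta^2$. In the inductive step we use \eqref{e:step} to add the contributions of $d=0$ and $d=1$. The mixed terms cancel, because $D_0,D_1$ are diagonal with opposite determinants.

For arbitrary finitely supported $u$, \eqref{e:coord} gives
$$(1+r_0)\sum_n\xi_n^2=2\langle u,(1-H)u\rangle,\qquad (1-r_0)\sum_n\eta_n^2=2\langle u,(1+H)u\rangle .$$
Thus $1\mp H=B_\pm^TB_\pm$, where $B_\pm$ are bidiagonal, $B_+u$ is a multiple of $\xi$, and $B_-u$ is a multiple of $\eta$. For a solution it follows that
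$$B_+B_+^T\xi=(1-z)\xi,\qquad B_-B_-^T\eta=(1+z)\eta.$$
These are three-term recurrences with bounded coefficients, and their off-diagonal coefficients are bounded away from zero. As $\max I\to0$, they converge uniformly to $y_{k+1}+y_{k-1}=\mp2zy_k$. The same holds at every level $j$.

Suppose that all solutions of these recurrences satisfy $\max y_k^2\le\vartheta^L\sum y_k^2$ on every interval of $2^L$ integers. This always holds with $L=2$ and some $\vartheta<1$, since each of four consecutive terms is a bounded combination of two others. Solutions of the limiting recurrence with $|z|\le1$ are sinusoids or limits of sinusoids. They satisfy $\max y_k^2\le C_02^{-L}\sum y_k^2$ with $C_0$ absolute. So by compactness, the supposition holds with $\vartheta=e^\eps/2$ if $L$ is large and then $\max I$ is small.

By \eqref{e:gram}, $\mathcal N_j(k)\le\vartheta^L\mathcal N_{j+L}(\lfloor k/2^L\rfloor)$. Iterating gives
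$$u(n)^2\lesssim\vartheta^J\sum_{m\in\mathcal C}u(m)^2,$$
where $\mathcal C$ is the set of sites of the cell containing the edge $n$. By continuity this holds for all $z\in K_\ba$. The eigenfunction expansion \cite[Ch.~2]{Te} provides a measure $\varrho$ and real solutions $u_1,u_2$ with $d\mu_m(z)=(u_1(m;z)^2+u_2(m;z)^2)\,d\varrho(z)$ for all $m$. Hence
$$\mu_n(K_\ba)\lesssim\vartheta^J\sum_{m\in\mathcal C}\mu_m(K_\ba).$$

It remains to show that the last sum is $O(1)$. Let $H_{\mathcal C}$ be the restriction of $H$ to the interior sites of $\mathcal C$, and let $h(x)=\ell_\ba^2/((x-E_\ba)^2+\ell_\ba^2)$. Deleting the two outer edges of $\mathcal C$ changes $h(H)$ by an operator of rank at most $8$ and norm at most $1$. So the sum is $O(1+\operatorname{tr}h(H_{\mathcal C}))$.

The eigenvalues of $H_{\mathcal C}$ are simple. Each is an endpoint of some $K_\bb$ with $|\bb|=J$. Indeed, at any other energy all $J$ steps \eqref{e:step} are invertible, so a solution vanishing at both ends of $\mathcal C$ is zero. Grouping the words $\bb$ by their common prefix with $\ba$, we get
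$$\operatorname{tr}h(H_{\mathcal C})\lesssim\sum_{k\le J}2^{J-k}(\ell_\ba/\ell_{\ba|k})^2\lesssim1$$
by \eqref{e:ratio}.
\end{proof}

\subsection{Fast dispersion for small parameters}

\begin{lemma}\label{lem:weak}
Let $\eps>0$. If $\max I$ is small enough in terms of $\eps$, then $Z_{0,J}(1/2)\le C(I,\eps)\,e^{\eps J}$ for all $r\in I^\N$ and all $J$.
\end{lemma}

\begin{proof}
The quantity $\max_{|x|\le1}\sum_{|\ba|=J}|g_\ba'(x)|^{-1}$ is submultiplicative. It is continuous in the parameters on $[0,1)^J$, since $1/g_\ba'$ is the derivative of a polynomial evaluated at $g_\ba(x)$.

At $r=0$ and $J=L$, that polynomial is the Chebyshev polynomial of degree $2^L$. Its derivative at $\cos\theta$ is at most $2^L\min(2^L,1/\sin\theta)$ in modulus. There is one point $g_\ba(x)$ for each $\theta$-interval $\pi2^{-L}[i,i+1]$. So the quantity is $O(L4^L)$, with an absolute constant. Taking $L$ large and then $\max I$ small, we obtain
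$$\sum_{|\ba|=J}\ell_\ba^{-1}\lesssim4^Je^{\eps J/4}\qquad\text{for all }J.$$
Lemma~\ref{lem:deloc} with $\eps/4$ now gives $\mathcal M_J(1/2)\lesssim e^{3\eps J/4}$. Apply Lemma~\ref{lem:meas} to $r$ preceded by three elements of $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Choose $\rho_k\downarrow0$ so that Lemma~\ref{lem:weak} holds with $\eps=1/k$ whenever $\max I\le2\rho_k$. Take $\rho_1$ small in terms of $\eps_0$. Let $0=n_1<n_2<\cdots$ be integers, to be chosen. Let the $r_j$ be independent, with $r_j$ uniform on $[\rho_k,2\rho_k]$ for $n_k\le j<n_{k+1}$.

Suppose that $n_{k+1}\le K<n_{k+2}$. Then $(r_0,\dots,r_K)$ lies in $I^{K+1}$ for $I=[\rho_{k+1},2\rho_1]$, and its density is at most $\rho_{k+1}^{-K-1}$. Apply Proposition~\ref{prop:red} on this interval, with $\beta=1/2$, $\eps=1/k$, and $q,L$ large in terms of $k$. If $n_{k+1}$ is large, then $\mathcal E_K$ has probability at most $2^{-K}$.

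Next apply Lemma~\ref{lem:weak} on $[\rho_{k+1},2\rho_k]$, which defines the same disc $\mathcal D$. For large $L$, it bounds the factor of each full block beyond position $n_k$ by $e^{2L/k}$. Hence $\Pi_{J,L}(1/2)\le C(k,n_k)e^{2J/k}$ for $J\le K$.

Choose $n_{k+1}$ large in terms of $k$ and $n_k$. Then, outside $\mathcal E_K$,
$$\|e^{-itH_r}\|_{\ell^1\to\ell^\infty}\le2^{-K(1/2-3/k)}\qquad\text{for }2^K\le|t|\le2^{K+1}.$$
By the Borel--Cantelli lemma, $H=2H_r$ almost surely satisfies the upper bound. The lower bound is Proposition~\ref{prop:limits}.
\end{proof}

\subsection{The exact exponent}
Let the $r_j$ be independent, with a common bounded density supported in $I$. For large $q$, the Borel--Cantelli lemma shows that almost surely only finitely many of the events $\mathcal E_K$ occur.

\begin{proof}[Proof of Theorem~\ref{thm:exact}(1)]
By Kingman's subadditive ergodic theorem, almost surely
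$$
\lim_{J\to\infty}\frac1J\log Z_{3,J}(\beta)=\mathscr P(\beta):=\lim_{L\to\infty}\frac1L\,\mathbb E\log Z_{0,L}(\beta).
$$
This holds for all $\beta$ simultaneously, by Lipschitz continuity. By \eqref{e:ratio}, $\mathscr P$ increases with slope at least $2\log2$. Lemmas~\ref{lem:meas} and~\ref{lem:deloc} give $\mathscr P(0)<0$. So
$$\beta_*:=\max\{\beta\le1/2:\ \mathscr P(\beta)\le0\}$$
is positive.

Given $\eps>0$, take $L$ large. Birkhoff's theorem gives $\Pi_{J,L}(\beta_*)\le C(r)e^{\eps J}$ almost surely. So Proposition~\ref{prop:red} gives $\beta(H_r)\ge\beta_*$.

If $s<D(H_r)$, then $\mathcal M_k(s/2)$ is bounded in $k$, by the definition of $D$. Lemma~\ref{lem:meas} then gives $\mathscr P(s/2)\le0$. Thus $D(H_r)/2\le\beta_*\le\beta(H_r)$, and \eqref{e:easy} gives equality throughout.

Dispersion excludes eigenvalues. By \eqref{e:dist}, each $K_\ba$ loses a definite proportion of its length at the next step, so $\sigma(H_r)$ has measure zero. The spectrum is therefore purely singular continuous.
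\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}(2)]
Lemma~\ref{lem:weak} and the bound on the slope of $\mathscr P$ give $\beta_*\to1/2$ as $s\to0$. On $[-1,1]$ we have $|g'_{\pm,\rho}|\le(1-\rho^2)/(4\rho)$. Hence $2\beta_*\le\dim_H\sigma(H_r)\to0$ as $s\to1$.

For continuity, it suffices to prove
\begin{equation}\label{e:super}
Z_{0,J}\,Z_{J+6,K}\lesssim Z_{0,K}\qquad(K\ge J+6).
\end{equation}
Indeed, together with submultiplicativity this gives $\mathscr P=\frac1L\mathbb E\log Z_{0,L}+O(1/L)$, uniformly over laws supported in $I$. So $\mathscr P$ is continuous in the law, and then so is $\beta_*$.

By \eqref{e:meas} and Lemma~\ref{lem:deloc}, $\|G^\kappa_{\bd,\ba}\|$ decays exponentially in $|\ba|$, uniformly on $\mathcal D$ and in the parameters. Let $G_j$ be the product $G=G^\kappa_{\bd,\ba}$ with its first $j$ factors removed. Then $|dz_j/d\zeta|=|\det G_j|$, so
$$
\|G^{-1}\partial_\zeta G\|\lesssim\sum_j\|G_j^{-1}\|\,\|G_j\|\,|\det G_j|=\sum_j\|G_j\|^2\lesssim1 .
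$$
Thus $\|G(\zeta)\|$ varies by a bounded factor on $\mathcal D$.

Fix states and sequences that attain the maxima in $Z_{0,J}$ and $Z_{J+6,K}$. The word $---$ sends every state to $(0,0)$. So some word $\bc$ of length $6$, beginning with $---$, sends every state to the initial state of the second factor.

The first two factors of $G_{\mathbf e,\bc}$ are $N_0D_{e_0}N_1D_{e_1}$. All entries of $N_1$ are bounded away from zero, since $\operatorname{Re}z_2<0$ keeps $z_1^2$ away from $1$. The matrices $D_0,D_1$ span the diagonal matrices. So the $G_{\mathbf e,\bc}$, $\mathbf e\in\{0,1\}^6$, uniformly span all $2\times2$ matrices. It follows that for all matrices $F,F'$
$$\sum_{\mathbf e}\|FG_{\mathbf e,\bc}F'\|^4\gtrsim\|F\|^4\|F'\|^4.$$
Summing over the words $\ba\bc\bb$ gives \eqref{e:super}.
\end{proof}

\subsection{The Salem property}

\begin{proof}[Proof of Theorem~\ref{thm:salem}]
Let $\Theta_{j,k}(s)=\sum_{|\ba|=k-j}\ell_\ba^s$, formed with $r_j,\dots,r_{k-1}$. By \eqref{e:dist}, $\Theta_{i,k}\asymp\Theta_{i,j}\Theta_{j,k}$. So $\frac1k\log\Theta_{0,k}(s)$ converges almost surely to a deterministic function of $s$, which is continuous and strictly decreasing. It has a zero $s_0\in(0,1]$. The covers by the intervals $K_\ba$ show that $\dim_H\sigma(H_r)\le s_0$.

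Take $s=s_0$ from now on. Let $\nu$ be a weak limit point of the measures
$$\nu_k=\Theta_{0,k}^{-1}\sum_{|\ba|=k}\ell_\ba^{s_0}\delta_{E_\ba}.$$
It is a probability measure on $\sigma(H_r)$. Take $T=2^K$, the tiles and $\mathcal Z$ as in the proof of Proposition~\ref{prop:red}, and put
$$
\mathcal S_J(\zeta)=\sum_{\ba\in\mathcal Z,\ |\ba|=J}(\pm g_\ba'(\zeta))^{s_0}e^{-itg_\ba(\zeta)},
$$
where the sign makes $\pm g_\ba'(0)$ positive. For $k>K$, split each word of length $k$ after its prefix in $\mathcal Z$. With Cauchy's formula, this gives
$$
|\widehat{\nu_k}(t)|\lesssim\sum_{J\le K}\Theta_{0,J}^{-1}\max_{[-1,1]}|\mathcal S_J|\lesssim\sum_{J\le K}\Theta_{0,J}^{-1}\int_\Gamma|\mathcal S_J||d\zeta| .
$$

On the polydisc of Theorem~\ref{thm:sum}, the amplitudes in $\mathcal S_J$ are bounded by $T^{-s_0/2}\prod_l\big(C\ell_{\ba^{(l)}}^{s_0/2}\big)$, with the $\ell_{\ba^{(l)}}$ evaluated at $r^*$. Apply that theorem, Markov's inequality and the Borel--Cantelli lemma exactly as before. For each $\eps>0$ we obtain, almost surely for all large $K$,
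$$\int_\Gamma|\mathcal S_J||d\zeta|\le T^{-s_0/2+\eps}\,\Theta_{0,J}^{1/2}$$
for all $J\le K$ and all $t\in T^{-1}\Z$ with $T\le|t|\le2T$. Since $\Theta_{0,J}=e^{o(J)}$ and $\widehat\nu$ is Lipschitz, we conclude that $|\widehat\nu(t)|\le|t|^{-s_0/2+o(1)}$.
\end{proof}

\section{Limits on the rate of dispersion}\label{sec:limits}

Both arguments below are standard, and we include them for completeness.

\begin{proof}[Proof of Proposition~\ref{prop:limits}]
The vector $H^k\delta_0$ is supported in a ball of radius $O(k)$. The Taylor series of $e^{-itH}$ then shows that, for some $C$ and all large $|t|$, at least half of the $\ell^2$ mass of $e^{-itH}\delta_0$ lies in $\{|n|\le C|t|\}$. So some entry is $\gtrsim|t|^{-d/2}$.

Now let $d=1$ and let $H$ be periodic. By Rellich's theorem, its Floquet matrix has an eigenvalue $E(\theta)$ and a unit eigenvector $\psi(\theta)$ that are analytic in $\theta\in\R$. Since $E$ is bounded, $E''(\theta_0)=0$ for some $\theta_0$.

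Let $\chi\ge0$ be a fixed smooth bump, let $\eps=c|t|^{-1/3}$, and let $u$ have Floquet transform $\chi((\theta-\theta_0)/\eps)\psi(\theta)$. Then $|u(n)|\lesssim\eps(1+\eps|n|)^{-2}$, so $\|u\|_{\ell^1}\lesssim1$. For the integer $k$ nearest to $tE'(\theta_0)$, the phase $k\theta-tE(\theta)$ varies by $O(\eps+c^3)$ on the support of the bump. For small $c$, this gives $\|e^{-itH}u\|_{\ell^\infty}\gtrsim\eps$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AG} G. Alpan and A. Goncharov, \emph{Orthogonal polynomials on generalized Julia sets}, Complex Anal. Oper. Theory 11 (2017).
\bibitem{BZ} D. Bambusi and Z. Zhao, \emph{Dispersive estimate for quasi-periodic Schr\"odinger operators on 1-d lattices}, Adv. Math. 366 (2020).
\bibitem{BS} J.-M. Barbaroux and H. Schulz-Baldes, \emph{Anomalous quantum transport in presence of self-similar spectra}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 71 (1999).
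\bibitem{BGH} M. Barnsley, J. Geronimo and A. Harrington, \emph{Almost periodic Jacobi matrices associated with Julia sets for polynomials}, Comm. Math. Phys. 99 (1985).
\bibitem{BBM} J. Bellissard, D. Bessis and P. Moussa, \emph{Chaotic states of almost periodic Schr\"odinger operators}, Phys. Rev. Lett. 49 (1982).
\bibitem{BDFY} A. Black, D. Damanik, J. Fillman and G. Young, \emph{Dispersive estimates for limit-periodic Schr\"odinger operators}, arXiv:2611.31497.
\bibitem{BD} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. 27 (2017).
\bibitem{CT} J. P. Chen and A. Teplyaev, \emph{Singularly continuous spectrum of a self-similar Laplacian on the half-line}, J. Math. Phys. 57 (2016).
\bibitem{DFY} D. Damanik, J. Fillman and G. Young, \emph{Optimal dispersion for discrete periodic Schr\"odinger operators}, arXiv:2505.14475.
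\bibitem{dFEM} T. de Fernex, L. Ein and M. Musta\c{t}\u{a}, \emph{Multiplicities and log canonical threshold}, J. Algebraic Geom. 13 (2004).
\bibitem{KeT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
\bibitem{KPG} R. Ketzmerick, G. Petschel and T. Geisel, \emph{Slow decay of temporal correlations in quantum systems with Cantor spectra}, Phys. Rev. Lett. 69 (1992).
\bibitem{KoT} A. Kostenko and G. Teschl, \emph{Dispersion estimates for the discrete Laguerre operator}, Lett. Math. Phys. 106 (2016).
\bibitem{La} Y. Last, \emph{Quantum dynamics and decompositions of singular continuous spectra}, J. Funct. Anal. 142 (1996).
\bibitem{Le} G. Leclerc, \emph{Fourier decay of equilibrium states and the Fibonacci Hamiltonian}, arXiv:2507.23731.
\bibitem{LSS} G. Leclerc, M. Sabri and T. Sahlsten, \emph{Arbitrarily fast quantum dispersion in long-range crystals}, arXiv:2608.27326.
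\bibitem{PS} D. Pelinovsky and A. Stefanov, \emph{On the spectral theory and dispersive estimates for a discrete Schr\"odinger equation in one dimension}, J. Math. Phys. 49 (2008).
\bibitem{Sah} T. Sahlsten, \emph{Fourier transforms and iterated function systems}, survey, arXiv preprint (2023).
\bibitem{Sa} R. Salem, \emph{On singular monotonic functions whose spectrum has a given Hausdorff dimension}, Ark. Mat. 1 (1951).
\bibitem{SK} A. Stefanov and P. Kevrekidis, \emph{Asymptotic behaviour of small solutions for the discrete nonlinear Schr\"odinger and Klein--Gordon equations}, Nonlinearity 18 (2005).
\bibitem{Te} G. Teschl, \emph{Jacobi Operators and Completely Integrable Nonlinear Lattices}, Amer. Math. Soc., 2000.
\end{thebibliography}

\end{document}
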